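\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Shadowing, mixing and smooth realization]{Shadowing property, mixing and smooth realization on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed connected manifold of dimension at least two carries $C^\infty$ diffeomorphisms which are topologically mixing and have the shadowing property. They can be found arbitrarily $C^\infty$-close to the identity, with a set of fixed points of almost full volume. Their periodic pseudo-orbits are traced by periodic orbits of the same period. Consequently they have the periodic specification property, and their invariant measures form the Poulsen simplex.
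\end{abstract}
\maketitle

\section{Introduction}

The shadowing property entered dynamics through the work of Anosov and Bowen, as a topological expression of uniform hyperbolicity. Much of hyperbolic theory turned out to need only shadowing and some recurrence (see \cite{AH,Bowen,Moo}). For instance, Li and Oprocha \cite{LO} proved that a non-trivial weakly mixing system with the shadowing property has uniformly positive entropy of all orders, and that its invariant measures form the Poulsen simplex. These results do not use expansivity. This leads to the question of how far they reach beyond Anosov diffeomorphisms in smooth dynamics and, first of all, which manifolds carry smooth mixing systems with the shadowing property.

For homeomorphisms there is no obstruction. Shadowing is $C^0$-generic \cite{PP}, and Guih\'eneuf and Lefeuvre \cite{GL} showed that a generic conservative homeomorphism of a compact connected manifold of dimension at least two has both shadowing and specification. Such maps have infinite entropy \cite{Gui}, so they are not conjugate to diffeomorphisms.

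For diffeomorphisms the known results point towards rigidity. Shadowing implies structural stability if it is $C^1$-robust \cite{Sakai} or Lipschitz \cite{PTi}, so a transitive diffeomorphism with either property is Anosov. Abdenur and D\'iaz \cite{AD} conjectured the same implication for $C^1$-generic diffeomorphisms and proved it for tame ones. Shadowing also fails for large classes of transitive partially hyperbolic maps \cite{BDT}. The smooth transitive examples that we know from the literature come from Anosov diffeomorphisms by topological conjugacies, finite quotients and products. The basic non-expansive one is the quotient of a hyperbolic automorphism of $\T^2$ by $\pm\id$, which acts on the sphere (see \cite{ACCV}) and can be smoothed as in \cite{Katok}. These constructions reach only very special manifolds.

We prove that \emph{every closed connected manifold of dimension at least two carries a mixing $C^\infty$ diffeomorphism with the shadowing property, arbitrarily $C^\infty$-close to the identity} (Theorem~\ref{thm:main}). So the circle is the only exception. For the Bernoulli property, the corresponding existence problem was solved by Katok \cite{Katok} and by Brin, Feldman and Katok \cite{BFK}. Their maps are built from a system on a disc. That method is not available here, because pseudo-orbits can drift across the boundary of the disc, and true orbits have to follow them.

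Our diffeomorphism is the limit of a sequence of maps, each equal to the identity outside an isolating block in the sense of Conley \cite{Conley}. At each step we enlarge the block by a thin network of very slow tubes and saddles. This creates a hyperbolic set which traces all pseudo-orbits with a prescribed accuracy, and which later steps do not change. The main difficulty is that the network creates new orbits. We have to prevent any non-hyperbolic recurrence among them, and to trace them as well, with exact timing.

Three ideas are borrowed. Koropecki and Pujals \cite{KP} used horseshoes near an invariant circle to trace the drift along it, in a non-transitive example. Lemma~\ref{lem:plug}, which realizes arbitrary transition maps by small perturbations, is a local version of results of Turaev \cite{Turaev} and of Berger, Gourmelon and Helfter \cite{BGH}, and its proof follows their method. The use of small dimension to avoid tangencies is classical \cite{PT}.

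\section{Preliminaries}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$, $m=n-1$ and $\T=\R/\Z$. Diffeomorphisms and vector fields are of class $C^\infty$.

\subsection{Topological dynamics}
A sequence $(x_k)_{k\in\Z}$ is a \emph{$\delta$-pseudo-orbit} of $f$ if $d(f(x_k),x_{k+1})<\delta$ for all $k$. It is \emph{$\eps$-traced} by $x$ if $d(f^k(x),x_k)<\eps$ for all $k$. The map $f$ has the \emph{shadowing property} if for each $\eps>0$ there is $\delta>0$ such that all $\delta$-pseudo-orbits are $\eps$-traced. It is \emph{chain transitive} if for each $\delta>0$ any two points are joined by a finite $\delta$-pseudo-orbit. It is \emph{mixing} if for all non-empty open sets $U,V$ we have $f^k(U)\cap V\ne\emptyset$ for all large $k$.

\subsection{Hyperbolic sets}
All hyperbolic sets in this paper are compact and have one-dimensional unstable bundle. We use the stable manifold theorem, the inclination lemma and the following facts.
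\begin{itemize}
\item[(H1)] A hyperbolic set has a compact neighborhood $V$ whose maximal invariant set is hyperbolic and expansive, and which has the following property. For each $\zeta_0>0$ there is $\zeta>0$ such that every finite or infinite $\zeta$-pseudo-orbit in $V$ is $\zeta_0$-traced, and a periodic one is traced by a periodic point of the same period \cite{KH}.
\item[(H2)] A compact invariant set is hyperbolic if all its minimal subsets are hyperbolic (with the same unstable dimension) and no non-zero tangent vector over it has a bounded orbit \cite{SS}.
\end{itemize}

For an invariant measure $\mu$ on a hyperbolic set, put $\chi_\mu=\lim_k\frac1k\int\log\|Df^k|_{E^s}\|\,d\mu$. We call the set \emph{thin} if it is totally disconnected and $h_\mu+\chi_\mu/3<0$ for all such $\mu$.

\begin{lem}\label{lem:thin}
Let $\Lambda$ be a thin hyperbolic set.
\begin{enumerate}
\item The maximal invariant set in a small enough compact neighborhood of $\Lambda$ is thin.
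\item Let $(t,y)\in\R\times\R^m$ be coordinates on an open subset of $M$, and consider the arcs of unstable manifolds of $\Lambda$ in this subset. For almost every $\xi\in\R^m$, the function $t+\langle\xi,y\rangle$ is non-constant on each of these arcs, and its critical values along them form a null set.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a neighborhood which is a finite disjoint union of compact sets smaller than an expansivity constant. Itineraries embed its maximal invariant set in a shift, so this set is totally disconnected. The inequality persists because $h_\mu$ and $\chi_\mu$ are upper semicontinuous.

(2) Put $u_k=\frac1k\log\|Df^k|_{E^s}\|$. The upper semicontinuous functions $h_\mu+\frac13\int u_k\,d\mu$ decrease along $k=2^j$ to a negative limit. By compactness one of them is negative everywhere, so for some $u=u_k$ the pressure of $u/3$ is negative.

Write local unstable manifolds as graphs in finitely many charts. If the backward orbits of $x$ and $x'$ are $\rho$-close for $j$ steps, their graphs are within $\mathrm{const}\cdot\exp(\sum_{i=1}^ju(f^{-i}x)+j\kappa)$ of each other, where $\kappa\to0$ as $\rho\to0$. Using $(j,\rho)$-spanning sets, we see that the family of these graphs has Hausdorff dimension at most $1/3$ in the uniform metric. Taking iterates and subarcs, we get countably many families of curves $[0,1]\to\R\times\R^m$, each bounded in $C^2$ and of dimension at most $1/3$. Every arc under consideration is a union of such curves.

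The function $t+\langle\xi,y\rangle$ can be constant on a curve only if $\Delta t+\langle\xi,\Delta y\rangle=0$, where $(\Delta t,\Delta y)\ne0$ is the difference of its endpoints. The set of these differences has dimension less than one, so the corresponding affine hyperplanes form a null set of vectors $\xi$.

Finally, take a $C^2$-bounded set of functions on $[0,1]$ with diameter $d$ in the uniform metric. Divide $[0,1]$ into $O(d^{-1/2})$ intervals of length at most $d^{1/2}$. All the critical values attained on one of these intervals lie in a single interval of length $O(d)$. So the critical values have measure $O(d^{1/2})$. Since $1/3<1/2$, the claim follows.
\end{proof}

\subsection{Plugs}
Let $T_v(t,y)=(t+v,y)$ on $\R\times\R^m$. The orbits of $T_v$ are parametrized by $(\theta,y)\in\T\times\R^m$, where the \emph{phase} is $\theta=t/v\bmod1$. A \emph{plug with step $v$} is a diffeomorphism $g$ of $\R\times\R^m$ which strictly increases $t$ and equals $T_v$ outside a compact subset of $(0,1)\times\R^m$, its \emph{support}. Each orbit of $g$ follows one orbit of $T_v$ in the past and one in the future. This defines the \emph{transition map} of $g$, a diffeomorphism of $\T\times\R^m$.

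\begin{lem}\label{lem:plug}
For every $r\ge1$ and every closed ball $Q\subset\R^m$ there are $c,v_0>0$ and a compact set $L\subset(0,1)\times\R^m$ with the following property. Let $E$ be the end of a compactly supported isotopy of $\T\times\R^m$ starting at the identity, and let $S$ be compact with $S\cup E(S)\subset\T\times Q$. Then for every $v\in(0,v_0)$ there is a plug $g$ with step $v$ and support in $L$ such that $\|g-\id\|_{C^r}\le cv$ and the transition map of $g$ equals $E$ on $S$.
\end{lem}

\begin{proof}
Call a diffeomorphism $E$ of $\T\times\R^m$ \emph{good} if the conclusion holds for every compact $S$, with $c,v_0,L$ allowed to depend on $E$ and $S$. Placing rescaled plugs one after another shows that compositions of good maps are good.

\emph{Step 1.} Let $P$ be a positive homothety or the time-one map of a compactly supported vector field on $\R^m$. Then $(\theta,y)\mapsto(\theta,P(y))$ is good: use the time-one map of $v(\partial_t+Y_t)$ for a suitable compactly supported field $Y_t$ tangent to $\R^m$. The shear $(\theta,y)\mapsto(\theta+\tau(y),y)$ is good as well. Indeed, cut off $\tau$ and use the field $v(1-vb(t)\tau(y))^{-1}\partial_t$, where $b$ is a bump function of integral one.

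\emph{Step 2.} For good $E$ with $S\cup E(S)\subset\T\times Q$, the constants can be chosen to depend only on $Q$ and $r$. To see this, fix an open ball $Q_1\supset Q$ and a bump function $b(t,y)$ which equals $1$ on $[\frac13,\frac23]\times Q_1$ and is independent of $y$ over $Q_1$. Replace $v\partial_t$ by $(v(1-b)+v'b)\partial_t$. For arbitrarily small values of $v'$, the extra time spent by the lines over $Q_1$ is an integer. Identify $Q_1$ with $\R^m$ by a diffeomorphism which is the identity on $Q$. In $(\frac13,\frac23)\times Q_1$ insert a plug for $E$ with step $v'$, translated so that the phases match. If $v'$ is small enough, this plug is within $v$ of the identity.

\emph{Step 3.} Fix $v$. Every diffeomorphism $\kappa$ supported over a given ball and sufficiently $C^r$-close to the identity is the transition map of a plug within $2v$ of the identity. Indeed, write $\kappa=\kappa_2\kappa_1$ with each $\kappa_i$ close to the identity and supported over a proper arc of $\T$. Lift $\kappa_1$ and $\kappa_2$ to two successive strips of width less than $v$, and compose the lifts with $T_v$.

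\emph{Step 4.} The map $(\theta,y)\mapsto(\theta,y+a(\theta))$ is good. It equals $P^{-1}\kappa P$, where $P(y)=\mu y$ and $\kappa(\theta,y)=(\theta,y+\mu a(\theta))$. Given $v$, choose $\mu$ so small that Step 3 applies to a cut-off of $\kappa$. By Step 2, the cost of realizing $P$ and $P^{-1}$ on the relevant sets does not depend on $\mu$.

\emph{Step 5.} We now know that the fields $a(\theta)\partial_{y_j}$, $Y(y)$ and $\tau(y)\partial_\theta$, with $Y$ and $\tau$ compactly supported, have good flows. Moreover
\[
[a\partial_{y_1},Y]=a\,\partial_{y_1}Y,\qquad
[a\partial_{y_1},\tau\partial_\theta]=a\,(\partial_{y_1}\tau)\,\partial_\theta-\tau a'\,\partial_{y_1}.
\]
So the Lie algebra they generate contains, over any given ball, all fields of the forms $a(\theta)Y(y)$ and $a(\theta)\tau(y)\partial_\theta$. By Fourier expansion it is $C^\infty$-dense over that ball. By the product formulas for the flows of sums and brackets, the map $E$ in the lemma is a $C^\infty$-limit of good maps near $S$. Given $v$, we can therefore write $E=\tilde E\kappa$ on $S$, with $\tilde E$ good and $\kappa$ as in Step 3. Apply Step 2 to $\tilde E$, with a ball slightly larger than $Q$.
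\end{proof}

\section{Diffeomorphisms supported in isolating blocks}

A \emph{block} is a compact $n$-dimensional submanifold with corners $N\subsetneq M$, possibly empty, together with a vector field $W$ near $\partial N$, such that:
\begin{itemize}
\item $\partial N$ is the union of two compact smooth hypersurfaces $\partial^-N$ and $\partial^+N$, which meet along their common boundary at a convex angle;
\item $W$ points strictly inward on $\partial^-N$ and strictly outward on $\partial^+N$;
\item $\partial^+N$ is a finite union of disjoint closed discs, called \emph{exits}.
\end{itemize}
Write $Z=M\setminus\Int N$, and consider a diffeomorphism $f$ with the following property.
\begin{itemize}
\item[(A1)] $f=\id$ on $Z$. Near $\partial N$, the map $f$ is the time-one map of $\varphi W$, where the smooth function $\varphi$ is positive in $\Int N$ and zero on $Z$.
\end{itemize}

For small $\tau>0$, let $O^+$ be the set of points of $\Int N$ which the flow of $W$ carries to $\partial^+N$ in time less than $\tau$. Define $O^-$ in the same way, using $-W$ and $\partial^-N$. The compact set $B=\Int N\setminus(O^+\cup O^-)$ is called a \emph{core}. The map $f$ sends the closure of $O^+$ in $\Int N$ into $O^+$, and $f^{-1}$ does the same for $O^-$. Hence every orbit visits $B$ during a single interval of time. The diameters of orbit segments outside $B$ tend to zero uniformly as $\tau\to0$.

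A point \emph{exits} if its forward orbit converges to a point of $\partial^+N$ from inside $N$. It \emph{enters} if its backward orbit converges in this way to a point of $\partial^-N$. Let $\Lambda$ be the set of points of $\Int N$ which do neither. It is the maximal invariant set in $B$.

\begin{defn}
The diffeomorphism $f$ is \emph{admissible}, with block $N$, if it satisfies (A1) and the following two conditions.
\begin{itemize}
\item[(A2)] $\Lambda$ is a thin hyperbolic set.
\item[(A3)] If $N\neq\emptyset$, there is a compact chain transitive set $\Lambda_*\subset\Lambda$ such that every component of $Z$ contains the forward limit of a point of $W^u(\Lambda_*)$ and the backward limit of a point of $W^s(\Lambda_*)$.
\end{itemize}
\end{defn}

For admissible $f$, the points of $\Int N$ which do not exit form $W^s(\Lambda)$, and those which do not enter form $W^u(\Lambda)$. An orbit segment in a core is close to $\Lambda$, except for a bounded number of steps at each end.

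\begin{lem}\label{lem:chain}
Every admissible diffeomorphism is chain transitive.
\end{lem}

\begin{proof}
Each component of $Z$ is a connected set of fixed points, so it is chain transitive. By (A3), all of $Z$ lies in one chain class. Since $\Lambda$ is totally disconnected, each $x\in\Lambda$ is approximated by points of $W^u(x)\setminus\Lambda$, which exit, and by points of $W^s(x)\setminus\Lambda$, which enter. So $\Lambda$ lies in the same class. Every orbit accumulates on $Z\cup\Lambda$ in both directions.
\end{proof}

The exiting points have coordinates $(t,y)\in\R\times\Int\partial^+N$. Here $y$ is the forward limit, and $t$ is the time along the flow of $\varphi W$ from a section, extended by $t\circ f=t+1$. We are free to add a function of $y$ to $t$. The space of exiting orbits is $\T\times\Int\partial^+N$, with \emph{exit phase} $\theta=t\bmod1$. In the same way the entering points have coordinates $(t^-,y^-)$, and their orbits form $\T\times\Int\partial^-N$.

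We use the inclination lemma near $\Lambda$ in the following form.
\begin{itemize}
\item[(H3)] Suppose that $x_j\to x\in W^s(\Lambda)$ and $f^{k_j}(x_j)\to b$, where $k_j\to\infty$, $x$ enters and $b$ exits. Then $b\in W^u(\Lambda)$. Let $\alpha$ be an arc crossing $W^s(x)$ transversally at $x'$, and let $I\ni b$ be a compact unstable arc of exiting points. Then $\alpha$ has subarcs $\alpha_j\to x'$ with $f^{k_j}(\alpha_j)\to I$ in $C^1$. Up to an error which tends to zero, all iterates of $\alpha_j$ are within
\[
\max\Big\{\sup_k d(f^kx,f^kx'),\ \sup_k\diam f^k(I)\Big\}
\]
of the corresponding iterates of $x_j$.
\end{itemize}

The next proposition describes where we shall inject orbits into the block, and where we shall collect them. Given $\eps'>0$, call an arc of exiting points \emph{short} if $t$ varies on it by less than $1$ and all its iterates have diameter less than $\eps'$.

\begin{prop}\label{prop:list}
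Let $f$ be admissible and let $\eps'>0$. We can choose
\begin{itemize}
\item the coordinate $t$,
\item a finite union $J\subset(0,1)$ of disjoint closed intervals, called \emph{windows},
\item finitely many disjoint closed discs $D_i\subset\Int\partial^-N$ of diameter less than $\eps'$,
\item closed curves $c_i\subset\T\times\Int D_i$, transverse to $W^s(\Lambda)$ and isotopic to circles $\T\times\{y\}$,
\end{itemize}
with the properties below. Let $K$ be the set of exiting points which lie in $W^u(\Lambda)$ or whose orbit belongs to some $c_i$.
\begin{enumerate}
\item $K/f$ is a compact lamination by curves, and $\theta$ has no critical value in $J$ along its leaves.
\item Every leaf arc on which $\theta$ stays in $J$ is short. From every point of $K$, in either direction along its leaf, there starts a short arc which crosses a window.
\item Let $x$ be an entering point whose orbit has diameter at least $\eps'$. Then there is $x'$, with orbit in some $c_i$, such that $|t^-(x)-t^-(x')|<1$ and $d(f^kx,f^kx')<\eps'$ for all $k\in\Z$. If $x\in W^s(\Lambda)$, then $x'\in W^s(x)$. Otherwise $x'$ lies on a short leaf arc which crosses a window and on which $\lfloor t\rfloor=\lfloor t(x)\rfloor$.
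\end{enumerate}
\end{prop}

\begin{proof}
Let $K_0$ be the set of exiting points of $W^u(\Lambda)$. By Lemma~\ref{lem:thin}(2), choose $t$ so that it is non-constant on each arc of $K_0$ and its critical values along $K_0$ form a null set. After adding a constant, no integer is a critical value.

In the space of entering orbits, $W^s(\Lambda)$ is a compact nowhere dense lamination by hypersurfaces. By compactness there are finitely many arcs transverse to it with the following property. For each entering $x\in W^s(\Lambda)$, some $x'\in W^s(x)$ has its orbit in the interior of one of the arcs, and satisfies the two inequalities of (3) with the bounds halved. This property survives $C^1$-small perturbations, and the removal of subintervals which miss $W^s(\Lambda)$.

Take a triangulation of $\partial^-N$ of mesh less than $\eps'$. After perturbing the arcs and the triangulation, the arcs meet each other, and the set lying over the codimension one skeleton, at only finitely many points, all outside $W^s(\Lambda)$. Cut the arcs near these points. Since $\theta$ is a submersion, we may also assume that it is non-constant on every subarc of exiting orbits.

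We claim that there are $b_0>0$ and finitely many further exiting orbits with the following property. For every exiting $x$ as in (3), some point $x'$, with orbit on the arcs or among the further orbits, satisfies the two inequalities of (3) and
\begin{equation}\label{eq:floor}
\lfloor t(x)\rfloor+b_0\le t(x')\le\lfloor t(x)\rfloor+1-b_0 .
\end{equation}
For orbits which spend a long enough time in a fixed core, the arcs suffice. Otherwise we could apply (H3) to a sequence of counterexamples, with $b_0\to0$ and with limit point $b\in K_0$ satisfying $0\le t(b)\le1$. Every small arc of $K_0$ around $b$ contains points with $0<t<1$, because integers are regular values. This gives a contradiction. The remaining orbits form a relatively compact set of exiting orbits, so finitely many further orbits suffice for them. We choose these off the skeleton.

Shrink the top-dimensional simplices to disjoint discs $D_i$ over which the arcs and the further orbits lie. By an isotopy of $\T\times\Int D_i$, move a circle $\T\times\{y\}$ onto a curve containing those which lie over $D_i$. We next make the rest of this curve transverse to $W^s(\Lambda)$. Work in coordinates in which the curve is a graph over $\T$, and replace each of its small pieces by two straight segments transverse to the nearby leaves. Put the vertices outside $W^s(\Lambda)$ and round them. After a further small perturbation, $\theta$ is non-constant on every subarc of exiting orbits. This defines $c_i$.

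By (H3), the orbits from the curves $c_i$ which spend a long time in the core lie on leaves that accumulate in $C^1$ on those of $K_0$. Hence $K/f$ is a compact lamination. The critical values of $\theta$ along its leaves form a closed set, which is null by our choice of $t$ and by Sard's theorem.

All leaf arcs of sufficiently small length $l_0$ are short. Indeed, their backward iterates contract while they are near $\Lambda$, and they spend a bounded time in the rest of the core. Take $l_0$ so small that $t$ also varies by less than $b_0$ on such arcs. By compactness, $\theta$ varies by at least a fixed positive amount on every leaf arc of length $l_0$. Now choose the windows among the regular values, so densely that each such arc crosses one of them, and so narrow that leaf arcs over a window have length less than $l_0$. This gives (1) and (2), and (3) follows from \eqref{eq:floor}.
\end{proof}

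\section{Shadowing at a prescribed scale}

This section is devoted to the inductive step.

\begin{prop}\label{prop:step}
There is an absolute constant $A$ with the following property. Let $f$ be admissible, with block $N$ and hyperbolic set $\Lambda$, and suppose that all exits have diameter less than $\eps$. For all $r\ge1$ and $\beta>0$ there are $\delta>0$ and an admissible diffeomorphism $f'$, with block $N'\supset N$ and hyperbolic set $\Lambda'$, such that:
\begin{enumerate}
\item $d_{C^r}(f,f')<\beta$, $\vol(N'\setminus N)<\beta$, and the exits of $N'$ have diameter less than $\beta$;
\item $f'=f$ near $\Lambda$;
\item every $\delta$-pseudo-orbit of $f'$ is $A\eps$-traced by a point of $\Lambda'$, and a periodic one is traced by a periodic point of $\Lambda'$ of the same period.
\end{enumerate}
\end{prop}

We first enlarge the block. We then define an auxiliary map $F$, which has transverse connections between saddles along a network, and a modification $f'$ of $F$, which discards all orbits that do not pass very near the saddles. The remaining orbits will form $\Lambda'$.

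\subsection{The new block}
Cover $Z$ by finitely many relatively open sets $U_a$ of diameter less than $\eps$, called \emph{cells}. We require that each $U_a\setminus\partial N$ is connected and that each exit lies in a cell. Two cells, possibly equal, are \emph{adjacent} if they intersect. Two places are \emph{close} if they lie in cells joined by a chain of adjacent cells of absolutely bounded length. The notation $O(\eps)$ also involves absolute constants only.

Choose $\eps'<\eps$ smaller than the Lebesgue number of this cover, the distances between distinct exits, and the distance from $\Lambda$ to $\partial N$. Apply Proposition~\ref{prop:list}. If $N=\emptyset$, just choose one window.

\emph{The graph.} Choose points $v_a\in U_a\setminus\partial N$. For each ordered pair of adjacent cells, draw an oriented arc from $v_a$ to $v_b$ in $(U_a\cup U_b)\setminus\partial N$. If $\Delta$ is an exit or one of the discs $D_i$, choose a cell $U_a\supset\Delta$ and draw an oriented loop at $v_a$ in $U_a\setminus\partial N$. Join this loop to $\Delta$ by an edge in $U_a$, called a \emph{spur}. The spur is oriented away from $\Delta$ if $\Delta$ is an exit, and towards $\Delta$ otherwise. Rearrange the arcs near each $v_a$ so that a single edge leaves $v_a$ and then branches in a binary tree.

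If $n\ge3$, make the arcs otherwise disjoint. If $n=2$, arrange that the incoming edges at $v_a$ are consecutive, make all crossings transverse and turn them into vertices. In this case also insert two extra vertices in every edge which is not a spur. We obtain an embedded oriented graph in which every vertex has one or two outgoing edges.

\emph{Stations.} A \emph{lens} is the set $\{|y|^2-1\le t\le0\}\subset\R\times\R^m$ with $W=\partial_t$. A \emph{handle} is the set $\{|s|\le1,\ |w|\le1\}\subset\R\times\R^m$ with $W=s\partial_s-w\partial_w$. Its origin is called a \emph{hub}, and the branch $\{s>0,\ w=0\}$ and its continuation form the \emph{separatrix} of the hub.

A \emph{station} with $k\in\{1,2\}$ arms consists of lenses numbered $0,\dots,k$ and of $k$ handles. The end $s=-1$ of the $i$-th handle is attached to the entrance face of lens $0$, and the end $s=1$ to the entrance face of lens $i$. We round the corners so created. The station is a ball. The exit of lens $0$ is its \emph{dump}, and the other exits are its \emph{outlets}.

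Choose an open disc in the entrance boundary of the station, such that the set $\Omega$ of its points which flow to the dump is connected and borders a piece of $W^s(p)$ for each hub $p$ of the station. Pushing this disc slightly inward, and rescaling $W$, we get a flow box $[0,1]\times\R^m$ in which $W=\partial_t$. We call it the \emph{box} of the station, and regard $\Omega$ as a subset of $\R^m$.

\emph{Tubes.} Put a tiny station at each vertex, with one arm for each outgoing edge. Along each edge attach a thin tube. It starts with the whole outlet, or with the whole exit of $N$. It ends on a disc over $\Omega$ in the next station, or on $D_i$. Extend $W$ so that it runs along the tube and points strictly inward on its lateral side. If $n=2$, put the dumps of the two extra stations of each edge on opposite sides of that edge.

After rounding corners, the union $N'$ of $N$, the stations and the tubes is a block whose exits are the dumps. We may assume that it satisfies the size conditions in Proposition~\ref{prop:step}(1).

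A hub is an \emph{emitter} if its outlet leads to some $D_i$. Every station has a hub which is not an emitter. The hub of the station at $v_a$ is called a \emph{home}. Near the end of each tube leading to a disc $D_i$, fix one more flow box. It is crossed by the separatrix of the emitter, and its section flows onto almost all of $D_i$.

\subsection{The new diffeomorphism}
Let $\psi\ge0$ be a smooth function which vanishes outside $\Int N'$ and is positive on $\Int N'\setminus\Int N$. We take $\psi=1$ on the boxes and on the parts of the handles reached from them. We also require that $\psi=0$ near a core of $N$. This core is chosen so large that orbit segments outside it have diameter less than $\eps'$, and that it meets all orbits from $K$, from the curves $c_i$, and of diameter at least $\eps'$.

For small $\eta>0$, replace $f$, near $\partial N$ and outside $N$, by the time-one map of $(\varphi+\eta\psi)W$. This changes $f$ by $O(\eta)$ in $C^r$, and the new map is $T_\eta$ in every box. We identify an $f$-orbit which meets the core with the new orbit that agrees with it there. Outside the core, and inside $N$, both follow the same lines of $W$. So on the compact sets that concern us, the old entrance and exit phases differ from the phases in the boxes by functions of $y$.

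We now insert plugs given by Lemma~\ref{lem:plug}. In the box leading to $D_i$, use a plug which sends the circle of orbits of the separatrix to $c_i$.

Next consider the box of a station. Let $C\subset\R^m$ be a closed ball whose interior contains all the lines that come from tubes. A passage through the box of an orbit coming in over $C$ is an \emph{arrival}. An orbit which comes in outside $C$ has just entered $N'$. Add a function of $y$ to the incoming phase, so that it agrees with the exit phase $\theta$ for the orbits identified above, if a spur brings them to this station. In these coordinates put
\[
G(\theta,y)=(\theta,\gamma(\theta)+\lambda y),\qquad(\theta,y)\in\T\times C.
\]
The loop $\gamma$ lies in $\Omega$, except for the following visits. In the interior of each window, and for each hub $p$ of the station, it crosses $W^s(p)$ transversally and returns at once. These visits take place in a small coordinate neighborhood $Y_p$, whose first coordinate $s_p$ is such that $s=s_p(y)e^t$ along the flow of $W$ through the handle.

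Choose $\lambda>0$ small. Then the image of $G$ lies over $\Omega\cup\bigcup_pY_p$. The preimage of each $W^s(p)$ is a finite union of graphs $\theta=\theta(y)$, which lie inside the windows and are $C^1$-close to constants. They are therefore transverse to $K$ and to the incoming separatrices. Moreover:
\begin{equation}\label{eq:cross}
\begin{gathered}
\text{a leaf arc of $K$, or an arc of an incoming separatrix, which crosses}\\
\text{a window meets $G^{-1}(W^s(p))$ for every hub $p$ of the station.}
\end{gathered}
\end{equation}
The embedding $G$ is isotopic to the inclusion, so it extends to a map to which Lemma~\ref{lem:plug} applies. Let $F$ be the diffeomorphism of $M$ obtained by inserting all these plugs.

The \emph{arrival time} $k$ of an arrival is the time at which the orbit lies in a fixed fundamental domain $\{0\le\theta<1\}$ behind the plug. For points coming from a given exit, it is determined by $\lfloor t\rfloor$. If the orbit leaves the plug at $(\theta,y)$ with $y\in Y_p$, then in the handle of $p$ it satisfies
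\[
s=\sigma e^{\eta j}\ \text{ at time } k+j,\qquad\text{where }\sigma=\mathrm{const}\cdot e^{\eta\theta}s_p(y).
\]
We call $\sigma$ the \emph{depth}. The arrival is a \emph{capture} at $p$ if $\sigma\ge0$. Captures occur only inside windows, and every other arrival ends in the dump.

Call $\sigma>0$ \emph{lost} for $p$ if the next arrival of the point $s=\sigma$ of the separatrix of $p$ exists and has $\theta\notin J$. The set of lost values is open and invariant under multiplication by $e^\eta$. It is non-empty; for emitters this follows from Proposition~\ref{prop:list}(1),(2). Choose $\nu>0$ and numbers $\rho_p>0$ such that all values in $\rho_p[e^{-2\nu},e^{2\nu}]$ are lost. For a large integer $\ell$, to be fixed later, put
\[
b_p=\rho_pe^{-\eta\ell}.
\]

Choose a smooth function $\omega_p\colon\R\to\R$ such that
\[
\omega_p'>0,\qquad \omega_p(\sigma)=\sigma\ \text{ for }\sigma\le b_p,\qquad \omega_p(\sigma)\le\sigma,\qquad \omega_p<b_pe^\nu.
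\]
Let $G'$ be obtained from $G$ by changing the coordinate $s_p$, at fixed $\theta$, so that the depth $\sigma$ becomes $\omega_p(\sigma)$. This is again an embedding isotopic to the inclusion. Define $f'$ in the same way as $F$, with $G'$ in place of $G$.

The balls $Q$ needed in Lemma~\ref{lem:plug} depend neither on $\eta$ nor on $\ell$. So $d_{C^r}(f,f')=O(\eta)$, uniformly in $\ell$. We fix $\eta$ so that Proposition~\ref{prop:step}(1) holds; this also fixes $F$. Assertion (2) is clear. From now on, $o(1)$ refers to $\ell\to\infty$.

A capture of depth greater than $b_p$ is \emph{irregular}, and all other arrivals are \emph{regular}. On regular arrivals $G=G'$, and the durations of the passage under $F$ and under $f'$ differ by a constant which depends only on the station and on $\ell$. So orbit segments of $F$ and of $f'$ correspond to each other when all their passages through station boxes are regular arrivals. We use this correspondence without further comment.

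\subsection{Hyperbolicity}
Let $\Gamma$ be the union of the $F$-orbits in $\Int N'$ which neither enter nor exit, and which never leave a station after crossing its box. This set is compact. It consists of $\Lambda$, the set $P$ of hubs, and orbits of the following kinds:
\begin{itemize}
\item from an emitter to $\Lambda$, through $c_i\cap W^s(\Lambda)$;
\item from $\Lambda$ or from a hub to a hub $p$, through an intersection of $G^{-1}(W^s(p))$ with $K$ or with an incoming separatrix.
\end{itemize}
All these intersections are transverse, so $\Gamma$ is hyperbolic by (H2). It is a countable union of compact zero-dimensional sets, and its invariant measures are carried by $\Lambda\cup P$. Hence it is thin.

By \eqref{eq:cross}, a hub whose outlet leads to a station is joined by orbits of $\Gamma$ to every hub of that station. Following the graph, we obtain chains of orbits of $\Gamma$, of diameter $O(\eps)$:
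\begin{itemize}
\item to any hub from a close home;
\item from any hub which is not an emitter to a close home;
\item between any two close homes.
\end{itemize}
We fix finitely many such chains and call them \emph{local connections}.

Cut each $f'$-orbit, after every capture of positive depth, at a moment when it is nearest to the hub. Since the depth is less than $b_pe^\nu$, the distance to the hub at this moment is $o(1)$. The pieces are called \emph{legs}. A leg is \emph{inner} if it does not enter, does not exit and contains no irregular capture. We note two facts.
\begin{itemize}
\item[(L1)] Inner legs, regarded as $F$-orbit segments, lie within $o(1)$ of $\Gamma$.
\item[(L2)] For large $\ell$, a capture at $p$ of depth at least $b_pe^{-2\nu}$ is followed by a leg which has no capture and exits, and whose arrival occurs a bounded time after it leaves the handle.
\end{itemize}
For (L1), a limit point of inner legs is a hub or has an $F$-orbit which satisfies the definition of $\Gamma$. For (L2), the leg follows the separatrix near a compact set of lost values.

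\begin{lem}\label{lem:adm}
For large $\ell$, the diffeomorphism $f'$ is admissible.
\end{lem}

\begin{proof}
Condition (A1) holds by construction. Let $\Lambda'$ be the set of points of $\Int N'$ which neither enter nor exit. By (L2), all legs of their orbits are inner. By (L1) and Lemma~\ref{lem:thin}(1), these orbits correspond to the orbits of a thin hyperbolic set of $F$. On the two sets, $f'$ and $F$ have the same first return map to the complement of the boxes, with the same derivative and with bounded return times. So $\Lambda'$ is hyperbolic and totally disconnected. By Abramov's formula, $h_\mu$ and $\chi_\mu$ are multiplied by the same factor under the correspondence of ergodic measures. Hence $\Lambda'$ is thin.

It remains to check (A3). The captures of orbits of $\Gamma$ have depth zero, so these orbits give orbits of $\Lambda'$. By the local connections, the hubs which lie in a given component $Z_1$ of $Z$ and are not emitters belong to one chain component of $\Lambda'$. Suppose that $N\ne\emptyset$. Some point of $W^u(\Lambda_*)$ exits into $Z_1$, so Proposition~\ref{prop:list}(2) and \eqref{eq:cross} give an orbit of $\Gamma$ from $\Lambda_*$ to one of these hubs. Some point of $W^s(\Lambda_*)$ enters from $Z_1$, so Proposition~\ref{prop:list}(3) gives an orbit of $\Gamma$ from an emitter in $Z_1$ to $\Lambda_*$. Therefore, whether or not $N$ is empty, all hubs other than emitters lie in a single chain component $\Lambda'_*$ of $\Lambda'$.

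Every dump receives the branch $s<0$ of the unstable manifold of such a hub $p$. Also, $W^s(p)$ contains points which enter directly next to each incoming tube, on all its sides, because $C$ is larger than the sections of the tubes. If $n\ge3$, removing the stations and tubes does not disconnect any component of $Z$. If $n=2$, every component of $M\setminus\Int N'$ borders a side of an edge which is not a spur, and hence contains the dump of one of the two extra stations. In both cases (A3) follows.
\end{proof}

\subsection{Tracing}
Fix a small $\zeta>0$. A \emph{route} is a $\zeta$-pseudo-orbit of $F$ in the $\zeta$-neighborhood of $\Gamma$, made of orbit segments joined near $\Lambda\cup P$, which satisfies the following condition. Whenever it has an arrival at time $k$ and later leaves the hub $p$, it leaves with
\begin{equation}\label{eq:route}
s=\sigma e^{\eta j}\ \text{ at time } k+j,\qquad\text{where }0<\sigma\le b_pe^{-2\nu}.
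\end{equation}
We read routes in the time of $f'$, changing the duration of each arrival by the constant mentioned above. Local connections become pieces of routes if we wait long enough at each hub.

If $\zeta$ is small, independently of $\ell$, then
\begin{equation}\label{eq:trace}
\text{every route is $O(\eps)$-traced by a point of $\Lambda'$.}
\end{equation}
Indeed, by (H1) the route is traced by an $F$-orbit with any prescribed accuracy. This orbit has the same arrival times, since the arrivals of $\Gamma$ take place in $J\subset(0,1)$. Comparing the coordinates $s$ when $s$ is about $1/2$, we see from \eqref{eq:route} that its depths are at most $b_pe^{-\nu}$. So all its arrivals are regular, and it corresponds to an orbit of $\Lambda'$. Inside the boxes, the error is at most the diameter of a station. By (H1), a periodic route gives a periodic orbit of the same period.

\begin{lem}\label{lem:route}
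Let $\ell$ be large. For every large enough core $B$ of $N'$ there is $T$ with the following property. Every $f'$-orbit which meets $B$ is $O(\eps)$-close, at all times, to a route. If the orbit enters, the route rests at a home close to its backward limit until $T$ steps before its first visit to $B$. If the orbit exits, the route rests at a home close to its forward limit from $T$ steps after its last visit to $B$.
\end{lem}

\begin{proof}
An orbit on the branch $s<0$ of a hub stays in one station, and a constant route will do. For the other orbits we keep the inner legs, which is allowed by (L1), and replace the remaining legs. The pieces are then joined at the cuts, where all of them are within $o(1)$ of a hub.

By (L2), a leg which follows a capture at $p$ and is inner, or ends with an irregular capture, starts with depth less than $b_pe^{-2\nu}$. So \eqref{eq:route} will hold provided that our replacements never delay a capture of the orbit and always start with depth at most $b_pe^{-2\nu}$.

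\emph{Case 1: a leg which does not enter, and which exits or ends with an irregular capture.} Such a leg has exactly one arrival. By compactness and (H3), for large $\ell$ one of two alternatives holds.
\begin{itemize}
\item[(a)] The leg starts at a hub $p$, and until its arrival it is $o(1)$-close to an orbit of the separatrix of $p$. If the leg follows a capture of depth $\sigma$, this orbit has parameter $\sigma(1+o(1))$.
\item[(b)] The leg is $o(1)$-close to $\Gamma$ up to and during a long passage near $\Lambda$, and then follows an orbit of $K\cap W^u(\Lambda)$.
\end{itemize}
In both alternatives we slide the limiting orbit along its leaf, until it lies in the stable manifold of a hub of the station of arrival. If the leg runs along a tube between two stations, the leaf is the circle of orbits of the separatrix, and everything takes place in a set of diameter $O(\eps)$. Otherwise we slide along a short arc, so that the orbit moves by $O(\eps')$ at all times. In alternative (b) the old and the new orbit are backward asymptotic. We switch to the new one during the long passage near $\Lambda$, and keep the beginning of the leg. Its depth, if it follows a capture at $p$, is less than $b_pe^{-2\nu}$ by (L2).

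Suppose that the leg ends with an irregular capture at $p'$. Then we slide inside the window of this capture to $G^{-1}(W^s(p'))$, using Proposition~\ref{prop:list}(2). The arrival time does not change. In alternative (a) no lost value is crossed, so the initial depth stays below $b_pe^{-2\nu}$.

Suppose that the leg exits. Then we slide to the stable manifold of a hub which is not an emitter, using Proposition~\ref{prop:list}(2) and \eqref{eq:cross}, and continue by a local connection to a home. In alternative (a) we slide in the direction of decreasing $\sigma$. The new initial depth is less than $b_pe^{2\nu}$ and is not lost, so it is less than $b_pe^{-2\nu}$.

\emph{Case 2: a leg which enters.} Such a leg passes through boundedly many stations and tubes, and through $N$ at most once.

Suppose first that it contains no $f$-orbit of diameter at least $\eps'$. Then it has diameter $O(\eps)$ and its ends are close. If it ends with a capture at $p$ of positive depth, replace it by a local connection from a home to $p$, with the same arrival time. Otherwise use a constant route at a home.

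Suppose now that it contains the $f$-orbit of a point $x$, of diameter at least $\eps'$. Take the point $x'$ given by Proposition~\ref{prop:list}(3). Its orbit comes from an emitter close to the backward limit of the leg. If $x\in W^s(\Lambda)$, this orbit lies in $\Gamma$. If $x$ exits $N$, slide $x'$ along the short arc of Proposition~\ref{prop:list}(3) into $G^{-1}(W^s(p))$. Here $p$ is the hub which captures the leg, or any hub of that station other than an emitter if there is no capture. The resulting orbit lies in $\Gamma$ and has the same arrival time as the leg. If there is no capture, continue it by a local connection to a home. In all cases, precede it by a local connection from a home to the emitter, placed early enough for \eqref{eq:route} to hold.

It remains to bound $T$. Only finitely many local connections are used. Sliding changes $t$ by less than $1$, and $|t^-(x)-t^-(x')|<1$. So the final connection ends a bounded time after the last arrival of the orbit. The initial connection starts a bounded time before its first capture, or before it reaches the core of $N$. All these events take place in $B$ if $B$ is large.
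\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Fix $\ell$ so that Lemmas~\ref{lem:adm} and~\ref{lem:route} hold. Only assertion (3) remains. Choose a large core $B$ of $N'$ such that orbit segments outside $\Int B$ have diameter less than $\eps'/10$, and points outside $B$ are within $\eps'/10$ of $Z$. Let $T$ be given by Lemma~\ref{lem:route} for a slightly larger core. Increase $T$ by the time that an orbit can spend between the two cores, and so that it exceeds the duration of every local connection.

Let $(x_k)$ be a $\delta$-pseudo-orbit of $f'$. Call the maximal intervals of time which it spends in $B$ \emph{trips}, and the complementary intervals \emph{gaps}. For small $\delta$, a pseudo-orbit can leave $B$ only into $O^+$, and it is then carried towards the boundary. So all gaps are longer than $10T$ if $\delta$ is small.

Except for a bounded number of steps at its ends, a trip lies in a neighborhood of $\Lambda'$ as in (H1). Hence, for small $\delta$, each trip extended by $3T$ steps at its ends is $\eps'/10$-traced by a true orbit which meets the larger core. A trip which is infinite in both directions is traced by a point of $\Lambda'$, periodic if the trip is periodic, and we are done. Otherwise Lemma~\ref{lem:route} gives a piece of a route which follows the extended trip within $O(\eps)$. At each finite end, this piece rests at a home close to the point of $Z$ nearest to the pseudo-orbit.

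Divide what remains of each gap into intervals of lengths between $T$ and $2T$. For small $\delta$, the pseudo-orbit moves by less than $\eps'/2$ during each of them. At each division time, choose the home of a cell containing a nearest point of $Z$. Consecutive homes are close, and so are the homes at the ends of the adjacent trips. Join them by local connections.

We have obtained a route which is $O(\eps)$-close to $(x_k)$, and \eqref{eq:trace} gives the tracing point. If $(x_k)$ is periodic, all choices can be made with the same period. The only exception is a pseudo-orbit with no trips and with period less than $T$. Such a pseudo-orbit has diameter less than $\eps'$, and it is traced by a home.
\end{proof}

\section{Mixing diffeomorphisms with the shadowing property}

\begin{thm}\label{thm:main}
Let $M$ be a closed connected manifold of dimension at least two, let $\mathcal U$ be a neighborhood of the identity in $\mathrm{Diff}^\infty(M)$, and let $\beta>0$. There is $f\in\mathcal U$ with the following properties.
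\begin{enumerate}
\item $f$ is topologically mixing.
\item $f$ has the shadowing property. More precisely, for every $\eps>0$ there are $\delta>0$ and a totally disconnected hyperbolic set $\Lambda$ such that every $\delta$-pseudo-orbit is $\eps$-traced by a point of $\Lambda$, and a periodic one is traced by a periodic point of the same period.
\item The set of points which are not fixed by $f$ has volume less than $\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
The map $f_0=\id$ is admissible, with empty block. Apply Proposition~\ref{prop:step} repeatedly, using at step $k$ the parameters $\eps=2^{-k}$, $r_k$ and $\beta_k<2^{-k-1}$. The last inequality makes the exits small enough for the next step. We obtain admissible maps $f_k$, with blocks $N_k$, hyperbolic sets $\Lambda_k$ and constants $\delta_k$.

Let $r_k$ increase to infinity and $\beta_k$ decrease so fast that $f_k$ converges in $C^\infty$ to a diffeomorphism $f\in\mathcal U$, with
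\[
\sum_k\beta_k<\beta\qquad\text{and}\qquad\sum_{j>k}\beta_j<\delta_k/2\quad\text{for all }k.
\]
Since $f=\id$ outside $\bigcup_kN_k$, assertion (3) holds.

The sets $\Lambda_k$ increase, and $f$ agrees with $f_k$ on $\Lambda_k$, together with its derivative. Every $\delta_k/2$-pseudo-orbit of $f$ is a $\delta_k$-pseudo-orbit of $f_k$. It is therefore $A2^{-k}$-traced by a point of $\Lambda_k$, whose orbits under $f$ and $f_k$ coincide. This proves (2).

By Lemma~\ref{lem:chain}, $f$ is a uniform limit of chain transitive maps, so it is chain transitive. It has a fixed point. Hence for each $\delta>0$ there is $k_0$ such that any two points are joined by $\delta$-pseudo-orbits of every length at least $k_0$. Together with shadowing, this gives (1).
\end{proof}

A transitive homeomorphism of the circle is conjugate to an irrational rotation, and so is not mixing. We thus obtain a complete answer to the question raised in the introduction.

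\begin{cor}
A closed connected manifold of positive dimension carries a mixing $C^\infty$ diffeomorphism with the shadowing property if and only if it is not the circle.
\end{cor}

Recall that $f$ has the \emph{periodic specification property} if for every $\eps>0$ there is $k_0$ such that any finitely many orbit segments, arranged cyclically with prescribed gaps of at least $k_0$ steps, are $\eps$-traced by a periodic orbit with the resulting period.

\begin{cor}
The diffeomorphism of Theorem~\ref{thm:main} has the periodic specification property and uniformly positive entropy of all orders. Its periodic measures are dense among its invariant measures, which form the Poulsen simplex. Its topological entropy is positive, and can be made arbitrarily small.
\end{cor}

\begin{proof}
Fill the gaps between the segments with $\delta$-pseudo-orbits, as at the end of the last proof, and apply Theorem~\ref{thm:main}(2). This gives periodic specification. Density of periodic measures is then Sigmund's theorem \cite{Sigmund}. Uniformly positive entropy of all orders follows from mixing and shadowing by \cite{LO}. Finally, the entropy is at most $n\log\max\|Df\|$, which is small near the identity.
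\end{proof}

The maps $f_k$ have wandering open sets, and they are all isotopic to the identity. The method therefore leaves two questions open.

\begin{que}
Does every closed connected manifold of dimension at least two carry a volume preserving mixing $C^\infty$ diffeomorphism with the shadowing property?
\end{que}

\begin{que}
Which isotopy classes of diffeomorphisms contain a mixing $C^\infty$ diffeomorphism with the shadowing property?
\end{que}

\end{document}
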